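\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newtheorem*{Con*}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[The isoperimetric problem with cubic symmetry]{The Isoperimetric Problem with Cubic Symmetry and the Schwarz P Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the isoperimetric regions of every volume fraction among the regions of Euclidean three space that have all the symmetries of the integer lattice. Below a critical volume fraction they are lattices of round balls. Above it they are bounded by genus three surfaces from the one-parameter family of constant mean curvature companions of the Schwarz P surface. At volume fraction one half the unique minimizer is the Schwarz P surface itself, as conjectured by Hauswirth, P\'erez, Romon and Ros.
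\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Triply periodic constant mean curvature (CMC) surfaces model the interfaces of two-phase materials. The usual justification is that such an interface should have least area among all surfaces with the same symmetry and the same volume fraction. For the Schwarz P surface, Ross \cite{Ross} proved the infinitesimal form of this statement, namely stability under volume preserving variations. Here we prove the global form, and we determine the minimizers for all other volume fractions as well.

Let $\T^3=\R^3/\Z^3$ and let $G$ be the group of the $48$ signed permutations of the coordinates. The $G$-invariant subsets of $\T^3$ correspond to the subsets of $\R^3$ invariant under the space group $Pm\bar3m$. A $G$-invariant region is called a \emph{minimizer} if it has least boundary area among all $G$-invariant regions of the same volume $v$. This least area is denoted by $I(v)$. Passing to complements, it suffices to consider $v\le\frac12$.

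There are two natural candidates. The first is a round ball, of area
\[
I_0(v)=(36\pi v^2)^{1/3}.
\]
The second comes from the Schwarz P surface. It has genus $3$, divides $\T^3$ into two congruent labyrinths, and has area
\[
A_P=3K/K'=2.3451028\ldots,
\]
where $K$ and $K'$ are the complete elliptic integrals of moduli $\frac12$ and $\frac{\sqrt3}2$, see \cite{Sch,GK}. It is the member $P_0$ of a family $P_q$, $0\le q<1$, of CMC surfaces, which are the Lawson conjugates of minimal surfaces in $\S^3$ spanning explicit geodesic quadrilaterals. We define them in Section~\ref{sec:conj}. Such companions were constructed by Karcher \cite{Ka}, building on Lawson \cite{La}; see also \cite{GB}, and \cite{ADSN,BHS} for numerical studies.

\begin{The}\label{thm:main}
There is a number $v_*\in[\frac16,\frac3{10})$ such that, up to the translation by $(\frac12,\frac12,\frac12)$, the minimizers of volume $v\le\frac12$ are as follows.
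\begin{enumerate}
\item For $v<v_*$ the only minimizer is the ball centered at the origin.
\item For $v_*<v<\frac12$ every minimizer is bounded by a connected surface of genus $3$ which is similar to $P_q$ for some $q\in(0,1)$. For $v=v_*$ the minimizers are the ball and at least one region of this kind.
\item For $v=\frac12$ the only minimizer is a labyrinth of the Schwarz P surface. In particular $I(\frac12)=A_P$.
\end{enumerate}
\end{The}

The problem was studied by Hauswirth, P\'erez, Romon and Ros \cite{HPRR}. They proved that the minimizers are balls for $v<\frac16$, obtained the bound $I(\frac12)\ge2.19$, and conjectured statement (3). Ros \cite{Ros} proved lower bounds of the same kind for the other cubic space groups.

The same article \cite{HPRR} conjectures that only spheres, cylinders and planes are isoperimetric in $\T^2\times\R$. This was disproved by Heller, Heller and Traizet \cite{HHT}, who found that a Lawson-type surface of genus $2$ does better for the equilateral torus. In $\T^3$ without a symmetry constraint the elementary candidates do win, by recent work of OpenAI \cite{OAI} and of Deng, Li and Liu \cite{DLL}, following partial results of Milman \cite{Mi}. In these results the sharp profile is given by elementary surfaces. In Theorem~\ref{thm:main} the minimizers are non-elementary on a whole interval of volumes, and they are identified there.

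The proof has three parts. The main one excludes all surfaces of higher genus, such as those of the type of Schoen's I-WP surface. Stability prevents the curvature of a minimizer from concentrating, which gives control of its parallel surfaces up to a definite distance. If the genus is too large, then either the inner or the outer parallel surfaces have less area than $I$ permits. Secondly, the remaining surfaces are classified through their conjugates in $\S^3$. Thirdly, a holonomy inequality for the Gauss map shows that these surfaces are strictly stable when they are nearly minimal, and this forces the mean curvature to vanish at $v=\frac12$. The only numerical work is the evaluation of explicit constants.

We do not compute $v_*$, and we do not prove that $v$ determines $q$ on the whole interval $[v_*,\frac12]$.

Section~\ref{sec:profile} collects the properties of $I$ and lists the possible topological types. Section~\ref{sec:typeP} classifies the minimizers of genus $3$, and Section~\ref{sec:stable} proves strict stability. The estimates for higher genus are in Section~\ref{sec:higher}, and Section~\ref{sec:proof} completes the proof. Appendix~\ref{app} treats the Plateau problem that defines $P_q$.

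\section{Isoperimetric regions with cubic symmetry}\label{sec:profile}

In this section we set up the comparison with parallel surfaces, reduce the possible minimizers to three classes, and derive first lower bounds for $I$.

\begin{Con*}
The boundary $\Sigma$ of a region $\Omega$ is oriented by the outer normal $N$. Its principal curvatures are $H\pm\mu$ with $\mu\ge0$, and the unit ball has $H=1$. We write $A$ for its area, $\chi$ for its Euler characteristic, and $W=H^2A$.
\end{Con*}

The Gauss curvature of $\Sigma$ is $H^2-\mu^2$, so
\begin{equation}\label{eq:GB}
\int_\Sigma\mu^2=W-2\pi\chi .
\end{equation}
If $H$ is constant, the Hopf differential is holomorphic. Hence, away from the umbilics, $\mu$ times the induced metric is flat, that is,
\begin{equation}\label{eq:Simons}
\Delta\log\mu=2(H^2-\mu^2).
\end{equation}

\subsection{The isoperimetric profile}
We use the following standard facts, see \cite{HPRR,Ros}. Minimizers exist for all $v\in(0,1)$, and their boundaries are smooth closed embedded CMC surfaces. The minimizers with volume in a compact subset of $(0,1)$ form a compact set in the smooth topology. The function $I$ is continuous on $[0,1]$, and $I(v)=I(1-v)$. Finally, the boundary of a minimizer is stable:
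\[
\mathcal Q(u):=\int_\Sigma|\nabla u|^2-2(H^2+\mu^2)u^2\ge0
\]
for all $G$-invariant Lipschitz functions $u$ with $\int_\Sigma u=0$.

Let $\Omega$ be an invariant region with smooth CMC boundary. Let $\Omega_t$ be the set where the signed distance from $\Omega$ is less than $t$, and let $v(t)$ be its volume. Define
\[
\bar A(t)=\int_\Sigma\big((1+Ht)_+^2-\mu^2t^2\big)_+ .
\]
By the coarea formula, $v'(t)$ is the perimeter of $\Omega_t$ for almost every $t$. Up to the cut locus, the Jacobian of the normal exponential map is $(1+Ht+\mu t)(1+Ht-\mu t)$, with both factors positive. Therefore
\begin{equation}\label{eq:parallel}
I(v(t))\le v'(t)\le\bar A(t)\quad\text{for almost every }t,
\end{equation}
and $I(v(t))\le\bar A(t)$ for all $t$ by continuity.

For small $|t|$ we have $v'(t)=\bar A(t)=A+2HAt+2\pi\chi t^2$. If $\Omega$ is a minimizer of volume $v_0$, then the area of $\partial\Omega_t$ as a function of the volume is a smooth function $J\ge I$ near $v_0$ with
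\begin{equation}\label{eq:support}
J(v_0)=I(v_0),\qquad J'(v_0)=2H,\qquad J^2J''+JJ'^2=4\pi\chi .
\end{equation}
This comparison goes back to \cite{BP}. By \eqref{eq:GB}, at $v_0$ we have
\[
J''=-\frac2{A^2}\int_\Sigma(H^2+\mu^2),\qquad (J^{3/2})''=-\frac3{A^{3/2}}\int_\Sigma\mu^2 .
\]
The first integral is positive, since no family of disjoint planes is $G$-invariant. So $I$ is strictly concave and $I^{3/2}$ is concave. It follows that
\begin{equation}\label{eq:mono}
I\text{ is strictly increasing on }[0,\tfrac12],\qquad I^{3/2}/v\text{ is nonincreasing},
\end{equation}
and that $H>0$ when $v_0<\frac12$. When $v_0=\frac12$ we replace $\Omega$ by its complement if necessary, so that $H\ge0$.

Balls of volume at most $\frac12$ are embedded, so $I\le I_0$ on $[0,\frac12]$. Concavity gives $3\sqrt W=(J^{3/2})'(v_0)\le I(v_0)^{3/2}/v_0$, and hence
\begin{equation}\label{eq:W4pi}
W\le4\pi\qquad\text{for }v_0\le\tfrac12 .
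\end{equation}

\subsection{Topological types}
A fundamental domain of $G$ is the tetrahedron $T=\{0\le z\le y\le x\le\frac12\}$, with vertices
\[
O_0=(0,0,0),\quad O_1=(\tfrac12,0,0),\quad O_2=(\tfrac12,\tfrac12,0),\quad O_3=(\tfrac12,\tfrac12,\tfrac12).
\]
Its faces $F_1,\dots,F_4$ lie in the mirrors $x=\frac12$, $z=0$, $x=y$ and $y=z$. Their outer normals are
\[
n_1=e_x,\qquad n_2=-e_z,\qquad n_3=\tfrac{1}{\sqrt2}(e_y-e_x),\qquad n_4=\tfrac{1}{\sqrt2}(e_z-e_y).
\]
An edge has order $m$ if its dihedral angle is $\pi/m$. The edges $O_0O_1$ and $O_2O_3$ have order $4$, the edge $O_0O_3$ has order $3$, and the others have order $2$. The translation by $(\frac12,\frac12,\frac12)$ normalizes $G$ and acts on $T=\T^3/G$ by exchanging $O_j$ and $O_{3-j}$.

The boundary $\Sigma$ of a smooth invariant region meets the mirrors and the edges orthogonally, and it avoids the vertices. So $S=\Sigma\cap T$ is a compact orientable surface with corners. If its corners lie on edges of orders $m_1,\dots,m_c$, then
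\begin{equation}\label{eq:chi}
\chi=48\chi(S)-24\sum_{i=1}^c\Big(1-\frac1{m_i}\Big).
\end{equation}
We say that $\Sigma$ is of \emph{type P} if $S$ is a disc with four sides, lying in $F_1,F_2,F_3,F_4$ in this cyclic order. Then the corners have orders $2,2,3,2$, the surface $\Sigma$ is connected of genus $3$, and $S$ separates $O_0O_1$ from $O_2O_3$.

\begin{Lem}\label{lem:types}
Let $\Omega$ be a minimizer with $v\le\frac12$. Then $\Omega$ is a ball centered at $O_0$ or $O_3$, or $\Sigma$ is of type P, or $\chi\le-12$.
\end{Lem}

\begin{proof}
No component of $S$ is planar, since a plane cannot be orthogonal to three faces of $T$. Applying stability to locally constant functions then shows that $S$ is connected.

Suppose that $S$ misses a face. Its images under the stabilizer of the opposite vertex form a closed embedded CMC surface in $\R^3$. By Alexandrov's theorem $S$ is spherical, so $\Omega$ is a union of $n$ congruent balls and $A=n^{1/3}I_0(v)$. Thus $n=1$, and the center is a fixed point of $G$.

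Now suppose that $S$ meets all four faces. Each corner contributes at most $-12$ to \eqref{eq:chi}. If $S$ is not a disc, then either it has a corner, or it has at least four boundary curves. In both cases $\chi\le-12$. If $S$ is a disc, then $c\ge4$, and $c\ge5$ gives $\chi\le-12$. If $c=4$, then $\partial S$ crosses all edges except one opposite pair. The orders of the corners are $(2,2,2,3)$, $(2,2,4,4)$ or $(2,3,4,4)$, which gives $\chi=-4$, $-12$ or $-16$. The first case is type P.
\end{proof}

\subsection{Comparison curves}
The argument of this subsection is that of \cite{HPRR,Ros}. For $\alpha,\beta>0$ define a function $C=C_{\alpha,\beta}(v)$ parametrically by
\[
C=\alpha-8\pi\tau^2,\qquad v=\beta-\alpha\tau+\tfrac{8\pi}3\tau^3,\qquad 8\pi\tau^2<\alpha .
\]
It satisfies $C'=16\pi\tau/C$ and $C^2C''+CC'^2=-16\pi$. The $\tau$-derivative of $v-C^{3/2}/\sqrt{36\pi}$ is $\sqrt C\,(4\sqrt\pi\,\tau-\sqrt C)$. So this function is minimal at $\tau=\sqrt{\alpha/24\pi}$, where it equals $\beta-\alpha^{3/2}\sqrt{2/(27\pi)}$. Consequently, if
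\begin{equation}\label{eq:admissible}
\alpha^{3/2}\sqrt{2/(27\pi)}\le\beta,
\end{equation}
then $C\le I_0$, and $C$ tends to $0$ at a positive value of $v$. If equality holds in \eqref{eq:admissible}, then $C$ touches $I_0$ at $v=\beta/3$.

\begin{Lem}\label{lem:comparison}
If \eqref{eq:admissible} holds, then $I/C$ has no local minimum of value less than $1$ at any $v_0\le\frac12$.
\end{Lem}

\begin{proof}
Let $r<1$ be such a value. Then $I(v_0)<I_0(v_0)$, so a minimizer of volume $v_0$ has $\chi\le-4$ by Lemma~\ref{lem:types}. Near $v_0$ we have $J\ge I\ge rC$, with equality at $v_0$. Hence \eqref{eq:support} gives $4\pi\chi\ge-16\pi r^3$, a contradiction.
\end{proof}

\begin{Cor}\label{cor:lower}
\begin{enumerate}
\item If $\alpha^3\le27\pi/8$, then $I\ge C_{\alpha,1/2}$. This applies to $\alpha=2.1968$. Moreover $I(\frac16)=I_0(\frac16)$.
\item Every minimizer of volume $\frac12$ has $W\le\frac15$.
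\end{enumerate}
\end{Cor}

\begin{proof}
In (1), the function $I/C_{\alpha,1/2}$ is symmetric about $\frac12$ and tends to $\infty$ at the ends of its domain, so Lemma~\ref{lem:comparison} applies to its minimum. The last assertion follows by taking $\alpha^3=27\pi/8$.

For (2), note that $A\le A_P$, so $A^{3/2}<3.6$. Let $h=1/\sqrt{5A}$, and let $C$ be the comparison curve with $C(\frac12)=A$ and $C'(\frac12)=2h$. With $x=1/(40\pi)$, its parameters are
\[
\alpha=A(1+x),\qquad \beta=\frac12+\frac{A^{3/2}}{8\sqrt5\,\pi}\Big(1+\frac{2x}3\Big).
\]
Thus $\alpha^{3/2}\sqrt{2/(27\pi)}<0.1555A^{3/2}$ and $\beta>\frac12+0.0177A^{3/2}$, so \eqref{eq:admissible} holds. If $H>h$, then $I\le J<C$ just to the left of $\frac12$. Then $I/C$ has a local minimum of value less than $1$, which is impossible.
\end{proof}

\section{Surfaces of type P}\label{sec:typeP}

We now describe the CMC surfaces of type P, first intrinsically and then through their conjugates. It is convenient to allow self-intersections. A \emph{type P immersion} is a $G$-equivariant CMC immersion $f\colon\Sigma\to\T^3$ of a genus $3$ surface which is generated by reflections from an immersed disc $S$ of the following kind. The four sides of $S$ lie in the planes of $F_1,\dots,F_4$, their outer conormals are $n_1,\dots,n_4$, and the angles of $S$ are $\frac\pi2,\frac\pi2,\frac\pi3,\frac\pi2$.

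\subsection{The flat structure}\label{sec:flat}
Let $G^+<G$ be the rotation subgroup, of order $24$. For a type P immersion, $\Sigma/G^+$ is a sphere with cone points of orders $2,2,2,3$. The Hopf differential is not identically zero, and it descends to a quadratic differential on this sphere with at most simple poles at the cone points. Since its degree is $-4$, it has four simple poles and no zeros. This has two consequences.

First, the only umbilics of $\Sigma$ are the points over the cone point of order $3$, and they are simple zeros of the Hopf differential.

Second, $\mu$ times the induced metric makes $\Sigma/G^+$ isometric to $E/\pm1$ for a flat torus $E$. We scale $E$ to have area $1$ and denote its area form by $dA_0$. Invariant functions on $\Sigma$ become even functions on $E$, and the integral of an invariant density over $\Sigma$ is $12$ times its integral over $E$.

\subsection{The conjugate quadrilaterals}\label{sec:conj}
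Identify $\R^3$ with the imaginary quaternions and $\S^3$ with the unit quaternions. For an immersed disc $f$ with $H=1$, the equation
\[
\tilde f^{-1}d\tilde f=df\times N
\]
is integrable, and $\tilde f$ is an isometric minimal immersion into $\S^3$. Conversely, every minimal disc in $\S^3$ arises in this way from a disc $f$ which is unique up to congruence \cite{La,Ka,GB}. Along the positively oriented boundary, $df\times N$ applied to the unit tangent is the outer conormal. So a side of length $\ell$ with constant conormal $n$ becomes a geodesic from a point $g$ to $ge^{\ell n}$.

Consider an embedded surface of type P with $H>0$ and $O_0O_1\subset\Omega$, scaled so that $H=1$. The positive order of the sides of $S$ is $F_1,F_2,F_3,F_4$. Hence their lengths satisfy
\begin{equation}\label{eq:closing}
e^{\ell_1n_1}e^{\ell_2n_2}e^{\ell_3n_3}e^{\ell_4n_4}=1 .
\end{equation}

\begin{Lem}\label{lem:closing}
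The solutions of \eqref{eq:closing} in $(0,\frac\pi2)^4$ are given by
\begin{equation}\label{eq:lengths}
\tan\ell_1=\frac{r(1-q)}{1+qr},\quad\tan\ell_2=\frac{q(1+r)}{1+qr},\quad\tan\ell_3=\sqrt2\,r,\quad\tan\ell_4=\sqrt2\,q,
\end{equation}
where $q\in(0,1)$ and $r=r(q)\in(0,\frac12)$ is the positive root of
\begin{equation}\label{eq:r}
(q-r)(1+2qr)=2qr .
\end{equation}
\end{Lem}

\begin{proof}
Put $t_j=\tan\ell_j$, $r=t_3/\sqrt2$ and $q=t_4/\sqrt2$. Up to positive factors, $e^{\ell_1n_1}e^{\ell_2n_2}$ and $e^{-\ell_4n_4}e^{-\ell_3n_3}$ are
\[
1+t_1\mathbf i+t_1t_2\mathbf j-t_2\mathbf k\qquad\text{and}\qquad(1+qr)+r(1-q)\mathbf i+(q-r-qr)\mathbf j-q(1+r)\mathbf k .
\]
These are proportional if and only if \eqref{eq:lengths} and \eqref{eq:r} hold. The condition $t_1>0$ means $q<1$. Equation \eqref{eq:r} is quadratic in $r$. The difference of its two sides is $q>0$ at $r=0$ and $(q-1)(q+\frac12)<0$ at $r=\frac12$, and it tends to $-\infty$ as $r\to\pm\infty$. So there is exactly one positive root, and it is less than $\frac12$.
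\end{proof}

Let $\Gamma_q\subset\S^3$ be the geodesic quadrilateral with these lengths and with left invariant tangent vectors $n_1,\dots,n_4$. A \emph{regular disc} spanning $\Gamma_q$ is a minimal disc with boundary $\Gamma_q$ which is smoothly immersed up to the boundary and has interior angles $\frac\pi2,\frac\pi2,\frac\pi3,\frac\pi2$. The following result is proved in Appendix~\ref{app}.

\begin{Pro}\label{pro:plateau}
For each $q\in(0,1)$ there is exactly one regular disc of area at most $1$ spanning $\Gamma_q$. It depends smoothly on $q$.
\end{Pro}

The conjugate of this disc is a CMC disc with four planar sides. We define $P_q$ to be the complete surface obtained from it by reflections, and $P_0$ to be the Schwarz P surface.

\begin{Pro}\label{pro:classification}
\begin{enumerate}
\item A type P immersion with $H=0$ parametrizes the Schwarz P surface.
\item An embedded CMC surface of type P with $H>0$ and $W\le4\pi$ is similar to $P_q$ for some $q\in(0,1)$.
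\end{enumerate}
\end{Pro}

\begin{proof}
If $H=0$, the form $df\times N$ is closed. Its primitive is a minimal disc in $\R^3$ bounded by a skew quadrilateral with edge vectors $\ell_jn_j$. These vectors add up to zero, so $(\ell_1,\dots,\ell_4)$ is proportional to $(1,1,\sqrt2,\sqrt2)$. A skew quadrilateral projects bijectively onto a parallelogram, so the disc is unique by Rad\'o's theorem \cite{Ni}. Thus $S$ is determined up to translation and homothety, and these are fixed by the four planes. This proves (1).

For (2), translate so that $O_0O_1\subset\Omega$ and scale to $H=1$. Then $S$ has area $W/48\le\pi/12$. By Lemma~\ref{lem:closing} and Proposition~\ref{pro:plateau}, it suffices to show that all $\ell_j<\frac\pi2$.

Each side of $S$ is a planar curvature line without interior umbilics, so its curvature is $1+\mu$ throughout or $1-\mu$ throughout. The third and fourth sides meet at an angle $\frac\pi3$ at a simple zero of the Hopf differential, so their signs are opposite. Let $\theta=\arctan(1/\sqrt2)<0.62$. The fourth side cuts off the corner of $F_4$ at $O_3\notin\Omega$, which has angle $\theta$. By Gauss--Bonnet in $F_4$ its total curvature is $-\theta$, so its curvature is $1-\mu$. The third side cuts off the corner of $F_3$ at $O_0\in\Omega$, and its total curvature is $\theta$. As its curvature is $1+\mu$, we get $\ell_3<\theta$.

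Integrating $\Delta f=-2N$ over $S$ gives $|\sum\ell_jn_j|\le\pi/6$. Pairing this vector with $e_x$, $e_y$ and $e_y+e_z$ yields
\[
\ell_1\le\frac{\ell_3}{\sqrt2}+\frac\pi6,\qquad\ell_4\le\ell_3+\frac{\sqrt2\pi}6,\qquad\ell_2\le\frac{\ell_3}{\sqrt2}+\frac{\sqrt2\pi}6 .
\]
All three bounds are less than $1.4$.
\end{proof}

\section{Strict stability of nearly minimal surfaces of type P}\label{sec:stable}

Corollary~\ref{cor:lower} bounds $W$ for a minimizer of volume $\frac12$. We show that this bound alone implies strict stability, and then deduce that such a surface is minimal if it is of type P.

\begin{Pro}\label{pro:stable}
Let $f$ be a type P immersion with $H\ge0$ and $W\le\frac15$. Then $\mathcal Q(u)\ge\frac25\int_\Sigma|\nabla u|^2$ for all invariant $u$ with $\int_\Sigma u=0$. Moreover $\mu^2\le4(8\pi+W)/A$.
\end{Pro}

We work on the torus $E$ of Section~\ref{sec:flat}. Define probability densities $p$ and $k$ on $E$, and constants $M$ and $\epsilon$, by
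\[
\mu^2dA=Mp\,dA_0,\qquad dA=\tfrac A{12}\,k\,dA_0,\qquad H\mu\,dA=\epsilon\,dA_0 .
\]
Here $p$ is a multiple of $\mu$ and $k$ is a multiple of $1/\mu$. By \eqref{eq:GB} and the Cauchy--Schwarz inequality,
\[
M=\frac{8\pi+W}{12}<2.112,\qquad\epsilon\le\frac{\sqrt{W(8\pi+W)}}{12}<0.188 .
\]

\subsection{The conformal type}

\begin{Lem}\label{lem:modulus}
The length $\ell$ of a shortest closed geodesic of $E$ satisfies $\ell^2\ge\pi/4$.
\end{Lem}

\begin{proof}
The geodesics parallel to a shortest one exhibit $E/\pm1$ as a cylinder of circumference $\ell$ and height $1/(2\ell)$. Each end is folded to a segment joining two cone points, and one of these segments joins two cone points of order $2$. Let $U_s$ be its $s$-neighborhood, $0<s<1/(2\ell)$, and put
\[
m(s)=\int_{U_s}(\mu^2+H^2)\,dA,\qquad\kappa(s)=\int_{U_s}(H^2-\mu^2)\,dA .
\]
Parametrize $\partial U_s$ by flat arclength on $[0,\ell]$ and lift it to a path in $\Sigma$. The endpoints of the lift differ by some $g\in G^+$. We have $g\ne1$, since otherwise the rotations about the other two cone points, of orders $2$ and $3$, would be inverse to each other. So $g$ is a rotation by an angle of at least $\frac\pi2$.

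By Gauss--Bonnet, parallel transport around $\partial U_s$ is the rotation by $\kappa(s)$ modulo $2\pi$, because each of the two cone points contributes $\pi$. Take a tangent frame along the lift that turns at a constant rate relative to a parallel frame so as to cancel this rotation. Together with $N$ it gives a path $F$ in $\mathrm{SO}(3)$ with $F(\ell)=gF(0)$. The squared angular speed of $F$ is $|N'|^2+\kappa^2/\ell^2$, and its length is at least $\frac\pi2$. Therefore
\[
\frac{\pi^2}4\le\ell\int_0^\ell|N'|^2+\kappa^2\le\ell\,\big(m'(s)+2\epsilon\ell\big)+m(s)^2,
\]
where we used that $dN$ has operator norm $\mu+H$.

Suppose $\ell^2<\pi/4$. Then $\ell m'\ge1.47^2-m^2$ and $m(0)=0$, so $m(s)\ge1.47\tanh(1.47s/\ell)$. Letting $s\to1/(2\ell)$ gives
\[
\frac{8\pi+2W}{24}\ge1.47\tanh\frac{2.94}\pi>1.07 .
\]
But the left side is less than $1.064$.
\end{proof}

A subset of $E$ of area $s$ has perimeter $L$ with $L^2\ge\min\{4\pi s,4\pi(1-s),4\ell^2\}$, see \cite{HHM}. So Lemma~\ref{lem:modulus} gives
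\begin{equation}\label{eq:isoE}
L^2\ge4\pi s(1-s),\qquad\lambda_1(E)=4\pi^2\ell^2\ge\pi^3 .
\end{equation}
As usual (see \cite{Ba}), the first inequality implies that the decreasing rearrangement $u^*$ of a function $u\in H^1(E)$ satisfies
\begin{equation}\label{eq:PS}
4\pi\int_0^1s(1-s)\,(u^{*})'(s)^2\,ds\le\int_E|\nabla u|^2 .
\end{equation}

\subsection{The distribution of the curvature}

\begin{Lem}\label{lem:distribution}
We have $p\le\frac85$ and $k\ge\frac25$. Every set $U\subset E$ of area $s$ satisfies $\int_Up\ge s^{8/5}$ and $\int_Uk\le s^{2/5}$.
\end{Lem}

\begin{proof}
The function $p$ is continuous and vanishes at exactly one point. Elsewhere it is real analytic, and $-\Delta\log p\le2Mp$ on $E$ by \eqref{eq:Simons}. Let $s(t)$ be the area of $\{p<t\}$. Its inverse function $p_*$ is the increasing rearrangement of $p$. It is continuous, and it is $C^1$ outside a discrete subset of $(0,1]$.

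For a regular value $t$, the divergence theorem on $\{p>t\}$ gives
\[
\int_{\{p=t\}}|\nabla p|\le2Mt\int_{\{p>t\}}p\le2Mt\,(1-s)\max p .
\]
By \eqref{eq:isoE}, the coarea formula and the Cauchy--Schwarz inequality,
\[
4\pi s(1-s)\le s'(t)\int_{\{p=t\}}|\nabla p| .
\]
Hence $sp_*'/p_*\le\gamma$, where $\gamma=\frac M{2\pi}\max p$. This means that
\begin{equation}\label{eq:power}
p_*(s\sigma)\ge s^\gamma p_*(\sigma)\qquad\text{for }s,\sigma\in(0,1].
\end{equation}
Taking $\sigma=1$ and integrating in $s$ gives $\max p\le1+\gamma$. So $\gamma\le0.337(1+\gamma)$, and $\gamma<\frac35$. Integrating \eqref{eq:power} in $\sigma$ gives $\int_0^sp_*\ge s^{1+\gamma}$.

The decreasing rearrangement $k^*$ of $k$ is a multiple of $1/p_*$, so $k^*(s\sigma)\le s^{-\gamma}k^*(\sigma)$. The same two integrations give $\min k\ge1-\gamma$ and $\int_0^sk^*\le s^{1-\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:stable}]
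The curvature bound follows from Lemma~\ref{lem:distribution} and the identity $\mu^2=\frac{8\pi+W}A\cdot\frac pk$.

Let $u$ be as in the statement, viewed as a function on $E$, and put $D=\int_E|\nabla u|^2$. Then $\int ku=0$. Writing $\Var_p$ and $\Var_k$ for the variances with respect to the two densities, we have
\[
\tfrac1{12}\mathcal Q(u)=D-2M\Var_p(u)-2M\Big(\int(k-p)u\Big)^2-\frac W6\Var_k(u).
\]
We estimate the last three terms. First, $\Var_p(u)\le\frac85\pi^{-3}D$ by \eqref{eq:isoE}.

Next, apply Lemma~\ref{lem:distribution} to the superlevel sets of $u$. This gives
\[
\int(k-p)u\le\int_0^1(s^{2/5}-s^{8/5})\,|(u^*)'|\,ds,
\]
and likewise for $-u$. Using \eqref{eq:PS} and $1-s^{6/5}\le\frac65(1-s)$, we obtain
\[
\Big(\int(k-p)u\Big)^2\le\frac D{4\pi}\cdot\frac{36}{25}\int_0^1s^{-1/5}(1-s)\,ds=\frac D{4\pi}.
\]

Finally, let $c$ be a median of $u$ and let $\varphi=(u-c)_\pm$. Then $\varphi^*(\frac12)=0$, so \eqref{eq:PS} gives
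\[
\varphi^*(s)^2\le\frac1{2\pi}\int_E|\nabla\varphi|^2\int_s^{1/2}\frac{d\sigma}\sigma\qquad\text{for }s\le\tfrac12 .
\]
Multiply by $k^*(s)$, integrate, and use Lemma~\ref{lem:distribution}. Adding the results for the two signs gives
\[
\Var_k(u)\le\int k(u-c)^2\le\frac D{2\pi}\int_0^{1/2}\sigma^{-3/5}d\sigma\le\frac D2 .
\]
Altogether $\frac1{12}\mathcal Q(u)\ge\big(1-4.224\,(0.052+0.080)-\frac1{60}\big)D\ge\frac25D$.
\end{proof}

\subsection{Deformation to the Schwarz surface}

\begin{Pro}\label{pro:half}
If a minimizer of volume $\frac12$ is bounded by a surface of type P, then this surface is the Schwarz P surface.
\end{Pro}

\begin{proof}
By Proposition~\ref{pro:classification}(1) it suffices to exclude $H>0$. By Corollary~\ref{cor:lower} we have $W\le\frac15$, so Proposition~\ref{pro:stable} applies. By the implicit function theorem, the surface lies in a locally unique smooth family $f_v$ of type P immersions, parametrized by the enclosed volume $v$. For immersions this is the algebraic volume, which is well defined modulo $1$, see \cite[Section~2.2]{HHT}. We use the continuous lift that starts at $\frac12$.

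Along the family $A'=2H$. The normal speed $u$ has $\int u=1$, and the Jacobi operator maps it to a constant. By stability, $u$ minimizes $\mathcal Q$ among invariant functions of integral $1$. Comparing with a constant function,
\[
2H'=A''=\mathcal Q(u)\le-\frac{16\pi+4W}{A^2}.
\]
As long as $H>0$, it follows that
\[
W'=H(AA''+2H^2)<0,\qquad\big(A(8\pi+W)\big)'=H(16\pi+4W+A^2A'')\le0 .
\]
So, as $v$ increases, $W$ stays at most $\frac15$, and $A$ increases by a factor less than $1.01$. By Proposition~\ref{pro:stable} the second fundamental forms are uniformly bounded. Immersions with these bounds subconverge smoothly, after reparametrization, to a type P immersion with $W\le\frac15$, where the implicit function theorem applies again. The family therefore extends for as long as $H>0$.

Since $H'\le-8\pi/A^2$, the value $H=0$ is reached at some $v=\frac12+\delta$ with
\[
0<\delta\le\frac{1.01^2A_P^{3/2}}{8\sqrt5\,\pi}<0.1 .
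\]
The final immersion is the Schwarz P surface by Proposition~\ref{pro:classification}(1). Its enclosed volume is $\frac12$ modulo $1$, a contradiction.
\end{proof}

We also obtain an upper bound for $I$. Define
\[
a(t)=A_P-8\pi t^2,\qquad w(t)=\tfrac12-A_Pt+\tfrac{8\pi}3t^3 .
\]
By Proposition~\ref{pro:stable} the Schwarz surface has $\mu<7$. So for $0\le t\le0.1$ its labyrinths have $\bar A(-t)=a(t)$ and $v(-t)\ge w(t)$. Then \eqref{eq:parallel} and \eqref{eq:mono} give
\begin{equation}\label{eq:upper}
I(w(t))\le a(t)\qquad\text{for }0\le t\le0.1 .
\end{equation}

\section{Minimizers of higher genus}\label{sec:higher}

A minimizer with $\chi\le-12$ has a large total curvature, so its parallel surfaces lose area quickly. This gain stops at the focal points, and we first have to show that the curvature cannot concentrate. We then prove an upper and a lower bound for $H$, which will turn out to be incompatible.

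\subsection{A reverse H\"older inequality}
Put $m_j=\frac1A\int_\Sigma\mu^j$ and $R=3+\sqrt5$. The idea of combining stability with the Simons identity is due to Schoen, Simon and Yau \cite{SSY}.

\begin{Lem}\label{lem:moment}
The boundary of a minimizer which is not a ball satisfies $m_4\le Rm_2^2$. Consequently, for $c>0$ and $0<m\le m_2$,
\begin{equation}\label{eq:truncation}
\frac1A\int_\Sigma(c^2-\mu^2t^2)_+\le c^2-mt^2+\frac{Rm^2t^4}{4c^2}.
\end{equation}
\end{Lem}

\begin{proof}
The function $\mu$ is Lipschitz with isolated zeros, and $\mu^2$ is smooth. By \eqref{eq:Simons},
\[
\Delta\mu^2=4|\nabla\mu|^2+4\mu^2(H^2-\mu^2),
\]
so $\int|\nabla\mu|^2\le\int\mu^4$. Stability with $u=\mu-m_1$ gives $\int\mu^4\ge2\int\mu^2(\mu-m_1)^2$, that is,
\[
m_4\le4m_1m_3-2m_1^2m_2 .
\]
This inequality is homogeneous in $\mu$, so we may assume $m_2=1$. Write $m_1=\cos\theta$ and $m_4=1+X^2$ with $\theta\in[0,\frac\pi2]$ and $X\ge0$. The Cauchy--Schwarz inequality for the covariance of $\mu$ and $\mu^2$ gives $m_3\le\cos\theta+X\sin\theta$. Hence
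\[
X^2\le\cos2\theta+2X\sin2\theta\le\sqrt{1+4X^2},
\]
and so $X^2\le2+\sqrt5$.

For \eqref{eq:truncation}, first replace $\mu^2$ by the smaller function $(m/m_2)\mu^2$. Then apply $(c^2-y)_+\le c^2-y+y^2/(4c^2)$.
\end{proof}

If $\chi\le-12$, then $m_2\ge H^2+24\pi/A$ by \eqref{eq:GB}. Taking this value for $m$ and $c=1+Ht>0$, we obtain $\bar A(t)\le\Phi(A,H,t)$, where
\begin{gather*}
\Phi(A,H,t)=A+2HAt-24\pi t^2+\mathcal E(A,H,t),\\
\mathcal E(A,H,t)=\frac{R\,(24\pi+H^2A)^2\,t^4}{4A\,(1+Ht)^2}.
\end{gather*}

\subsection{Inner and outer parallel surfaces}
To treat all volumes at once we allow dilations. For $\lambda\ge1$, the torus $\lambda\T^3$ has the profile $I_\lambda(v)=\lambda^2I(v/\lambda^3)$. By \eqref{eq:mono},
\begin{equation}\label{eq:dilation}
I_\lambda\ge I\ \text{ on }[0,\tfrac12],\qquad I_\lambda\text{ is increasing on }[0,\tfrac12].
\end{equation}
Lemma~\ref{lem:moment} and the bound $\bar A\le\Phi$ hold in $\lambda\T^3$, and so does \eqref{eq:parallel} with $I_\lambda$ in place of $I$.

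In the next two lemmas, $\Omega$ is a minimizer in $\lambda\T^3$ with $\chi\le-12$, $H\ge0$ and volume $v_0$. We fix $s\in[0,0.091]$, assume that
\[
w(s)\le v_0\le\tfrac12,
\]
and abbreviate $a=a(s)$ and $h=36s/a$. Note that $a\ge2.1369$ and $h\le1.5331$.

\begin{Lem}\label{lem:inner}
If $A\le a$, then $H<h$.
\end{Lem}

\begin{proof}
Suppose $H\ge h$, and let $0\le t\le t_1:=0.075$. Then $(1-Ht)_+\le1-ht$ and $m_2\ge h^2+24\pi/a$. So \eqref{eq:truncation} with $c=1-ht$ gives
\[
\bar A(-t)\le\Phi(a,h,-t)=a-72st-24\pi t^2+\mathcal E(a,h,-t).
\]
As a function of $s$, the term $\mathcal E(a,h,-t_1)$ is a product of positive increasing convex functions, hence convex. Its values at $s=0$ and $s=0.091$ are $0.10040\ldots$ and $0.16003\ldots$. Therefore
\[
\mathcal E(a,h,-t_1)\le0.1005+0.66s .
\]
Moreover $\int_0^{t_1}\mathcal E(a,h,-t)\,dt\le\frac{t_1}5\mathcal E(a,h,-t_1)$, and $v(-t_1)\ge w(s)-\int_0^{t_1}\bar A(-t)\,dt$ by \eqref{eq:parallel}. Inserting the numbers,
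\begin{align*}
\bar A(-t_1)&\le2.0215-4.74s-8\pi s^2,\\
v(-t_1)&\ge0.3332-2.153s+1.88s^2+8.37s^3 .
\end{align*}

We compare this with the point $(v_1,C_1)$ of the curve $C_{2.1968,\,1/2}$ that has parameter $\tau=0.08+1.08s$. It satisfies
\begin{align*}
C_1&\ge2.0359-4.343s-29.32s^2,\\
v_1&\le0.3286-2.198s+2.35s^2+10.56s^3 .
\end{align*}
Hence
\begin{align*}
C_1-\bar A(-t_1)&\ge0.0144+0.397s-4.19s^2,\\
v(-t_1)-v_1&\ge0.0046+0.045s-0.47s^2-2.19s^3 .
\end{align*}
Both right sides are concave in $s$ and positive at $s=0$ and $s=0.091$, so they are positive throughout. By \eqref{eq:dilation}, \eqref{eq:mono} and Corollary~\ref{cor:lower}(1),
\[
\bar A(-t_1)\ge I_\lambda(v(-t_1))\ge I(v_1)\ge C_1>\bar A(-t_1),
\]
a contradiction.
\end{proof}

\begin{Lem}\label{lem:outer}
Assume that $I(\frac12)=A_P$. If $s>0$ and $A=a$, then $H>h$.
\end{Lem}

\begin{proof}
Suppose $H\le h$. While $v(t)\le\frac12$ we have $v'(t)\ge I_\lambda(v(t))\ge a$. So $v(t)=\frac12$ at some time $t=us$ with
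\[
0\le u\le\frac{\frac12-w(s)}{s\,a}=\frac{A_P-\frac{8\pi}3s^2}{A_P-8\pi s^2}<1.07 .
\]
At this time $A_P\le I_\lambda(\frac12)\le\Phi(a,H,t)$.

For $0\le H'\le h$ we have $R(24\pi+H'^2a)^2/(4a)\le3962$, the largest value being attained at $H'=h$ and $s=0.091$. In particular $\mathcal E(a,H',t)\le3962\,t^4<a$. It follows that
\[
\partial_{H'}\Phi(a,H',t)\ge2t\,\big(a-\mathcal E(a,H',t)\big)\ge0 ,
\]
and so $A_P\le\Phi(a,h,t)$.

Put $\xi=st\le0.00887$. Then $t^4=s^2u^3\xi$, and $ht\ge15.35\,\xi$ because $a\le A_P$. The function $\xi/(1+15.35\,\xi)^2$ is increasing in this range, so
\[
\mathcal E(a,h,t)\le\frac{3962\,\xi}{(1+15.35\,\xi)^2}\,s^2u^3\le27.3\,s^2u^3 .
\]
Therefore
\[
0\le\Phi(a,h,t)-A_P\le s^2\big(-8\pi+72u-24\pi u^2+27.3u^3\big).
\]
The cubic in parentheses is increasing, since its derivative has negative discriminant. Its value at $u=1.07$ is less than $-0.9$. This is a contradiction.
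\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We treat the volume $\frac12$ first, because Lemma~\ref{lem:outer} depends on it.

\subsection{Half volume}
Let $\Omega$ be a minimizer of volume $\frac12$ with $H\ge0$. It is not a ball, since $A\le A_P<I_0(\frac12)$. If $\chi\le-12$, then Lemma~\ref{lem:inner} with $\lambda=1$ and $s=0$ gives $H<0$, which is false. So $\Sigma$ is of type P by Lemma~\ref{lem:types}, and it is the Schwarz P surface by Proposition~\ref{pro:half}. Its two labyrinths are exchanged by the translation by $(\frac12,\frac12,\frac12)$. This proves (3), and in particular $I(\frac12)=A_P$.

\subsection{The other volumes}
Let $\Omega$ be a minimizer of volume $v<\frac12$, and suppose that $\chi\le-12$. By \eqref{eq:mono} we have $A<A_P$. Put $s_1=0.091$.

If $A\ge a(s_1)$, then $A=a(s)$ for some $s\in(0,s_1]$. By \eqref{eq:upper} we have $I(w(s))\le I(v)$, so $w(s)\le v$. In this case we take $\lambda=1$ and $v_0=v$.

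If $A<a(s_1)$, take $s=s_1$ and dilate by the factor $\lambda>1$ with $\lambda^2A=a(s_1)$. Let $v_0=\lambda^3v$. The quotient $A^{3/2}/v$ is scale invariant. By \eqref{eq:mono} and $I\le I_0$, it lies between $2A_P^{3/2}$ and $\sqrt{36\pi}$. Hence
\[
\frac12>v_0\ge\frac{a(s_1)^{3/2}}{\sqrt{36\pi}}>0.2937>w(s_1).
\]

In both cases Lemmas~\ref{lem:inner} and~\ref{lem:outer} apply, and they give $H<h<H$. So $\chi\le-12$ is impossible. By Lemma~\ref{lem:types}, either $\Omega$ is a ball centered at $O_0$ or $O_3$, or $\Sigma$ is of type P. In the second case $H>0$ and $W\le4\pi$ by \eqref{eq:W4pi}. So $\Sigma$ is similar to some $P_q$ with $q\in(0,1)$, by Proposition~\ref{pro:classification}(2).

\subsection{The transition}
Since $I\le I_0$ and $I^{3/2}/v$ is nonincreasing, the volumes in $(0,\frac12]$ where $I=I_0$ form an interval $(0,v_*]$. Corollary~\ref{cor:lower} gives $v_*\ge\frac16$. By \eqref{eq:upper} with $t=0.09$, we have $I\le2.1416<I_0$ at $w(0.09)=0.29504\ldots$. So $v_*<\frac3{10}$.

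For $v>v_*$ the ball is not a minimizer. For $v<v_*$, the function $J$ of any minimizer touches $I_0$ from above. Since $I_0^2I_0''+I_0I_0'^2=8\pi$, equation \eqref{eq:support} gives $\chi\ge2$, so the minimizer is a ball. At $v_*$ the ball is a minimizer. So is any smooth limit of minimizers with volumes decreasing to $v_*$, and such a limit is of type P. This proves (1) and (2).\qed

\begin{Rem}
For $v$ close to $\frac12$ the minimizer is unique up to the translation by $(\frac12,\frac12,\frac12)$. Indeed, such minimizers are smoothly close to a labyrinth of the Schwarz surface. By Proposition~\ref{pro:stable} and the implicit function theorem, there is only one nearby invariant CMC surface enclosing each nearby volume.
\end{Rem}

\begin{Rem}
By reflection, Theorem~\ref{thm:main} also classifies the solutions of the relative isoperimetric problem in the tetrahedron $T$. They are bounded by spherical triangles centered at $O_0$ or $O_3$, or by CMC quadrilaterals separating the two edges of order $4$.
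\end{Rem}

\appendix
\section{The Plateau problem for $\Gamma_q$}\label{app}

We prove Proposition~\ref{pro:plateau} by the continuity method, letting $\Gamma_q$ shrink to a Euclidean quadrilateral. Two classical results are used.
\begin{itemize}
\item (Bol, see \cite{Ba}.) A disc with Gauss curvature $K\le1$, area $\mathfrak a$ and boundary length $L$ satisfies $L^2\ge\mathfrak a(4\pi-\mathfrak a)$.
\item (Barbosa and do Carmo \cite{BdC}.) A simply connected minimal domain in $\S^3$ with $\int(2-K)<\frac43\pi$ is stable with fixed boundary. Applied to a slightly larger domain, this shows that the first Dirichlet eigenvalue of the Jacobi operator is positive.
\end{itemize}

\subsection{The boundary curves}
By \eqref{eq:lengths} we have
\[
\ell_1<\arctan\tfrac12,\qquad\ell_2<\tfrac\pi4,\qquad\ell_3+\ell_4<\tfrac\pi2 ,
\]
so $\Gamma_q$ has length less than $\pi$.

The curve $\Gamma_q$ is not contained in a great sphere. Otherwise the left translated unit normal of this sphere would turn by the angle $\ell_1$ along the first side. At the two ends of this side it would be parallel to $n_4\times n_1$ and $n_1\times n_2$. These lines make an angle $\frac\pi4>\ell_1$, which is impossible. In particular, opposite sides of $\Gamma_q$ are disjoint.

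As $q\to0$, the rescaled curves $q^{-1}\Gamma_q\subset q^{-1}\S^3$ converge to the skew quadrilateral $\Gamma_0\subset\R^3$ with edge vectors $n_1,n_2,\sqrt2n_3,\sqrt2n_4$. The rescaled curves and metrics depend smoothly on $q\in[0,1)$.

For $q>0$, let $\mathcal M_q$ be the set of regular discs of area at most $1$ spanning $\Gamma_q$, up to reparametrization and rescaled by $q^{-1}$. Let $\mathcal M_0$ be the set of regular discs spanning $\Gamma_0$. By Rad\'o's theorem $\mathcal M_0$ has exactly one element, the conjugate of the Schwarz quadrilateral. Give $\mathcal M=\bigcup_q\mathcal M_q$ the smooth topology. We show that the projection $\mathcal M\to[0,1)$ is a proper local homeomorphism. It is then a covering with one sheet, which proves the proposition.

\subsection{Openness}
Consider an element of $\mathcal M_q$ with $q>0$, before rescaling, and let $\mathfrak a$ be its area. Bol's inequality gives $\mathfrak a<0.85$ and $\mathfrak a=O(q^2)$. So the area constraint is never active, and the rescaled areas stay bounded as $q\to0$.

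The principal curvatures are $\pm\mu$, and $K=1-\mu^2$. By Gauss--Bonnet $\int K=-\frac\pi6$. Hence
\begin{equation}\label{eq:small}
\int\mu^2=\mathfrak a+\frac\pi6<1.4,\qquad\int(2-K)=2\mathfrak a+\frac\pi6<\frac43\pi .
\end{equation}
So the Jacobi operator with Dirichlet conditions is invertible. The same holds for $q=0$, where the disc has total curvature $-\frac\pi6$ and is strictly stable.

The angles of the disc have the form $\pi/m$ and do not depend on $q$. Schwarz reflection in the sides therefore extends it to a smooth minimal immersion of a fixed surface without boundary. This immersion is equivariant under a representation of the reflection group of the quadrilateral, and the representation depends smoothly on $q$. Deform the immersion equivariantly with $q$, and look for minimal normal graphs given by functions that are odd under the reflections. The linearized operator is the Dirichlet Jacobi operator. By the implicit function theorem, $\mathcal M\to[0,1)$ is a local homeomorphism with smooth local inverses.

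\subsection{Compactness}
Consider a sequence in $\mathcal M$ with $q_j\to q\in[0,1)$. We claim that the curvatures are uniformly bounded. If not, rescale at points of maximal curvature. The side lengths and the distances between opposite sides are bounded below, so after rescaling they tend to infinity.

A subsequence then converges to a nonflat minimal surface in $\R^3$ whose boundary is empty, or a line, or a pair of rays meeting at an angle $\frac\pi2$ or $\frac\pi3$. By reflection, at most six copies of it form a complete nonflat orientable minimal surface without boundary. By \eqref{eq:small}, its total absolute curvature is at most $6\cdot1.4<4\pi$. This contradicts Osserman's theorem \cite{Os} that a finite total absolute curvature of such a surface is a positive multiple of $4\pi$.

The curvatures and the areas are therefore bounded. After extending the discs by reflection, a subsequence converges smoothly to an element of $\mathcal M_q$. So the projection is proper, and Proposition~\ref{pro:plateau} follows.\qed

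\end{document}
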